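\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\kk}{\Bbbk}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\nul}{null}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\maxdeg}{maxdeg}

\begin{document}

\title[Nearly linear degree bounds for toric ideals]
{Nearly linear bounds for the generating degrees of toric ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

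\begin{abstract}
Let $I_A$ be the ideal of a projective toric variety of degree $e$.
We prove that the largest degree of a minimal generator satisfies
\[
 \maxdeg(I_A)<2^{22}\,e\,\lceil\log_2(2e)\rceil^4 .
\]
The classical bound of Sturmfels is quadratic in $e$, and the
conjectured bound is $e$. Our estimate establishes the conjecture up
to a polylogarithmic factor, and shows that the optimal exponent of
$e$ is one. The proof rests on a structure theorem for two linearly
independent families of small joint volume: up to a quotient of
dimension $O(\log^2e)$, their relations are relations among the
differences of matched pairs, and these differences have rank
$O(\log e)$. Binomials of low degree are then obtained from cycles on
at most $e$ points of a shifted lattice, attached to a randomly chosen
triangulation. The result requires no hypothesis on the field, the
dimension, or the singularities.
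\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

The equations of a toric variety are the additive relations of a finite
set of lattice points, and its degree is the volume of their convex
hull. A minimal equation records two representations of one lattice
point that cannot be joined by smaller relations. In this paper we
bound the size of such relations by a nearly linear function of the
volume.

Let $A=(a_1,\ldots,a_n)$ be an integer matrix. We call $A$
\emph{homogeneous} if some linear form takes the value $1$ on every
column. In that case, for any field $\kk$, the toric ideal
\[
 I_A=(x^u-x^v: u,v\in\NN^n,\ Au=Av)\subset\kk[x_1,\ldots,x_n]
\]
is standard graded. Let $\vol(A)$ be the volume of
$\conv\{0,a_1,\ldots,a_n\}$, normalized so that a unimodular simplex of
the lattice $\ZZ A$ has volume one. For homogeneous $A$, this is the
degree of the projective variety defined by $I_A$; see
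\cite[Theorem~1.4]{Stu}. Write $\maxdeg(I_A)$ for the largest degree of
a minimal generator, with the value $0$ when $I_A=0$, and put
$e=\vol(A)$.

In his 1995 Santa Cruz lecture, Sturmfels raised for toric varieties
the conjectural inequality
\begin{equation}\label{eq:conjecture}
 \maxdeg(I_A)\le e;
\end{equation}
see~\cite[Conjecture~4.1 and Section~4]{Stu}. It would follow from the
regularity conjecture of Eisenbud and Goto~\cite{EG}. By decomposing
relations into circuits, he proved that
\begin{equation}\label{eq:classical}
 \maxdeg(I_A)\le e\cdot\codim I_A;
\end{equation}
see~\cite[Lemma~4.6]{Stu}. The codimension of a nondegenerate variety
can be as large as $e-1$, so the resulting bound in terms of the degree
is $e(e-1)$. We know of no subquadratic bound in the literature that
applies to all toric ideals. Our main result is nearly linear.

\begin{theorem}\label{thm:main}
Let $A$ be a homogeneous integer matrix, and let $e=\vol(A)$. Then
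\begin{equation}\label{eq:main}
 \maxdeg(I_A)<2^{22}\,e\,\lceil\log_2(2e)\rceil^4 .
\end{equation}
\end{theorem}

The binomial $x_2^e-x_1^{e-1}x_3$ generates a toric ideal of degree
$e$. Hence the largest generating degree among all homogeneous toric
ideals of degree $e$, in any number of variables, is $e^{1+o(1)}$.
One step of the proof is an estimate for sparse solutions, which also
holds for nonhomogeneous matrices.

\begin{theorem}\label{thm:support}
Let $A$ be an integer matrix with $e=\vol(A)$. Let $u\in\NN^n$ have
inclusion-minimal support $E$ among the nonnegative integer solutions
of a system $Au=b$. Then
\[
 |E|\le\rank(a_i:i\in E)+58\lceil\log_2(2e)\rceil^2 .
\]
\end{theorem}

For arbitrary prime ideals the situation is entirely different:
McCullough and Peeva~\cite{MP} showed that no polynomial in the degree
bounds the degrees of the generators. For toric ideals,
\eqref{eq:conjecture} is known for Cohen--Macaulay rings~\cite{EG},
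for curves~\cite{GLP}, and in codimension two~\cite{PS}. Hellus, Hoa,
and St\"uckrad~\cite{HHS} obtained a linear bound in the simplicial
case; see~\cite{GGG} for recent work on simplicial varieties with at
most one singular point. Caviglia and Hilmer~\cite{CH} recently bounded
the regularity of every homogeneous toric ideal by $e^e(e-1)$. The true
circuit conjecture, proposed as a route to~\eqref{eq:conjecture}, was
disproved by Tatakis and Thoma~\cite{TT}; its history is recounted
in~\cite[Section~6]{Hos}.

The closest predecessors of Theorem~\ref{thm:support} are due to
Eisenbrand and Shmonin~\cite{ES}, whose subset-sum argument we use, and
to Aliev, De Loera, Oertel, and O'Neill~\cite{ADOO}. When
$\ZZ A=\ZZ^d$, the latter authors find a solution with support of size
at most $d+\log_2\sqrt{\det(AA^T)}$. Their logarithmic term can be
linear in $e$, as it is for the Segre variety
$\mathbb P^1\times\mathbb P^{e-1}$.

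To construct a relation of small degree, we place at most $e$ points
of a shifted lattice in the parallelepipeds of a triangulation. Each
point is given a successor by adding and removing columns, and a cycle
of this map yields a binomial. Such pigeonhole arguments go back to
Gomory~\cite{Gom}; see also~\cite{EW}. The shifted lattice and the
convex function that certifies nontriviality follow Canny and
Emiris~\cite{CE}. Assigning to each unit of volume a column outside its
simplex is a combinatorial counterpart of the description of initial
terms of Chow forms in~\cite{KSZ}.

The difficulty is that all the added columns must come from one
prescribed monomial. A mixed-volume estimate achieves this with a loss
equal to the dimension of an intersection of two subspaces. We show
that when this dimension is much larger than $\log^2e$, many columns
occur in pairs whose differences span a small space. This is a
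structure of Cayley type; compare~\cite{HNP}, where the parameter is
the degree of the $h^*$-polynomial. In the small space, random sampling
in the manner of Vapnik--Chervonenkis~\cite{VC} and
Clarkson~\cite{Cla} replaces all the pairs by $O(\log^2e)$ of them.

The exact inequality~\eqref{eq:conjecture} is not proved here, and our
argument gives no corresponding bound for regularity or for Graver
bases. We have not optimized the constant in~\eqref{eq:main}, and
\eqref{eq:classical} remains the better estimate in small codimension.

Section~\ref{sec:volume} establishes the pairing structure and proves
Theorem~\ref{thm:support}. Section~\ref{sec:exchange} constructs
relations from triangulations. Section~\ref{sec:sampling} removes the
dependence on the dimension, and Section~\ref{sec:uniform} deduces
Theorem~\ref{thm:main}.

\section{Volumes, pairings, and sparse solutions}\label{sec:volume}

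Write $[n]=\{1,\ldots,n\}$ and $\NN=\{0,1,2,\ldots\}$. For a nonnegative
vector $p$, let $|p|$ be the sum of its coordinates. In this section
$X$ is a finite indexed family of rational vectors, possibly with
repetitions. Its real span is $\RR X$, its rank is $\rho$, and its
\emph{nullity} is $\nul(X)=|X|-\rho$. Normalize Lebesgue measure on
$\RR X$ so that $\ZZ X$ has covolume one. Then $\vol(X)$ is $\rho!$
times the measure of $\conv(\{0\}\cup X)$. It is a positive integer,
equal to one when $\rho=0$. For a rational subspace $U\subseteq\RR X$,
let $X/U$ be the family of images in $\RR X/U$.

From now on, $e$ is a positive integer bounding the volume of the
family under consideration, and
\begin{equation}\label{eq:L}
 L=\lceil\log_2(2e)\rceil,\qquad\text{so that}\qquad 2e\le2^L .
\end{equation}

\subsection{Volume inequalities}

\begin{lemma}[Subfamilies, quotients, and sums]\label{lem:volume}
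The following hold.
\begin{enumerate}
\item If $Y$ is a subfamily of $X$, then
$\vol(X)\ge\vol(Y)\vol(X/\RR Y)$.
\item For $t\in\NN$, there are at most $\vol(X)\binom{\rho+t}{t}$
distinct sums of at most $t$ members of $X$, repetitions being allowed.
\item If the members of $X$ are distinct and nonzero, then
$\vol(X)\ge\nul(X)+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\|x\|_X$ be the least coefficient sum of a nonnegative
combination of $X$ equal to $x$, with the value $+\infty$ if there is
none. Integration over the sublevel sets gives
\[
 \vol(X)=\int_{\RR X}\exp(-\|x\|_X)\,dx .
\]
Put $U=\RR Y$. Every $\bar x$ in the cone of $X/U$ has a lift $x$ with
$\|x\|_X=\|\bar x\|_{X/U}$, and
$\|x+y\|_X\le\|\bar x\|_{X/U}+\|y\|_Y$ for $y\in U$. Apply Fubini's
theorem, with the measure on $U$ normalized by $\ZZ X\cap U$. This
lattice contains $\ZZ Y$, so the integral over the fiber of $\bar x$ is
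at least $\vol(Y)\exp(-\|\bar x\|_{X/U})$. Now integrate over $\bar x$.

(2) Triangulate $K=\conv(\{0\}\cup X)$ by lattice simplices. The sums in
question are lattice points of $tK$. Place a simplex of normalized
volume $v$ at height one. A lattice point at height $t$ in its cone is
the sum of one of the $v$ lattice points of the half-open fundamental
parallelepiped and a nonnegative integer combination of the $\rho+1$
vertices. For each choice of the first summand, the coefficient sum of
the second is fixed and at most $t$. This leaves at most
$v\binom{\rho+t}{t}$ points. Sum over the simplices.

(3) Choose a triangulation of $K$ using all $|X|+1$ points. Its maximal
simplices can be ordered so that each one after the first shares a
facet with an earlier one, and hence contributes at most one new
vertex. There are therefore at least $|X|+1-\rho$ of them.
\end{proof}

In particular, volume does not increase on passing to a subfamily, or
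to the quotient by the span of a subfamily.

\begin{lemma}[Triangular pairs]\label{lem:triangular}
Let $b_1,\ldots,b_\rho$ be linearly independent rational vectors, and
let $J\subseteq[\rho]$. Let $(\delta_j)_{j\in J}$ be linearly
independent rational vectors with
$\delta_j\in\RR b_1+\cdots+\RR b_{j-1}$. Then the family $X$ consisting
of all $b_i$ and all $b_j+\delta_j$ satisfies $\vol(X)\ge2^{|J|/2}$.
\end{lemma}

\begin{proof}
We use induction on $|J|$, the case $J=\varnothing$ being clear. Let
$j=\max J$. After deleting vectors, we may assume $\rho=j$. Obtain $X'$
from $X$ by removing $b_j$ and $b_j+\delta_j$. Its rank is $k=j-1\ge1$.
We have $\ZZ X=\Lambda\oplus\ZZ b_j$, where
$\Lambda=\ZZ X'+\ZZ\delta_j$.

Put $K=\conv(\{0\}\cup X')$. For $0\le t\le1$, the section of
$\conv(\{0\}\cup X)$ on which the coefficient of $b_j$ equals $t$ is a
translate of $(1-t)K+t[0,\delta_j]$. Since $\Lambda$ contains $\ZZ X'$
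and $\delta_j$, the measure of this section with respect to $\Lambda$
is at least
\[
 (1-t)^k\,\frac{\vol(X')}{k!}
 +t(1-t)^{k-1}\,\frac{\vol(X'/\RR\delta_j)}{(k-1)!}.
\]
Integrating and multiplying by $(k+1)!$, we obtain
\begin{equation}\label{eq:recursion}
 \vol(X)\ge\vol(X')+\vol(X'/\RR\delta_j).
\end{equation}

The induction hypothesis applies to $X'$ with the set
$J\setminus\{j\}$. Let $i$ be the largest index for which $b_i$ occurs
in the expansion of $\delta_j$. Modulo $\delta_j$, the vector $b_i$ is
a combination of its predecessors, and the $b_l$ with $l<j$, $l\ne i$,
form a basis. The vectors $\delta_l$, $l\in J\setminus\{i,j\}$, remain
independent and satisfy the triangular condition for this basis. Thus
the induction hypothesis also applies to a subfamily of
$X'/\RR\delta_j$. By~\eqref{eq:recursion},
\[
 \vol(X)\ge2^{(|J|-1)/2}+2^{(|J|-2)/2}\ge2^{|J|/2}.\qedhere
\]
\end{proof}

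\subsection{Pairing two independent families}

\begin{proposition}\label{prop:pairs}
Let $X=(a_i)_{i\in P\sqcup Q}$ have $\vol(X)\le e$, and suppose that
$(a_i)_{i\in P}$ and $(a_i)_{i\in Q}$ are each linearly independent.
There are disjoint pairs $(\alpha_j,\beta_j)\in P\times Q$, $j\in J$,
such that
\[
 \nul(X)-4L^2\le|J|\le\nul(X),
\]
and the differences $\delta_j=a_{\alpha_j}-a_{\beta_j}$ span a space of
dimension at most $2L-2$.
\end{proposition}

\begin{proof}
We maintain a subspace $U$ spanned by members of $X$, together with
sets $P'\subseteq P$ and $Q'\subseteq Q$, each indexing a basis of
$\RR X/U$. Put $s=\dim(\RR X/U)$. To start, choose $P_0\subseteq P$ and
$Q_0\subseteq Q$ so that $P_0\cup Q$ and $P\cup Q_0$ index bases of
$\RR X$. Let $U$ be the span of the vectors indexed by $P_0\cup Q_0$,
and let $P'=P\setminus P_0$, $Q'=Q\setminus Q_0$. Then $s=\nul(X)$.
While $s>0$, perform one of the following two steps.

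If $a_\alpha-a_\beta\in U$ for some $\alpha\in P'$ and $\beta\in Q'$,
record the pair $(\alpha,\beta)$. Remove these indices from $P'$ and
$Q'$, and replace $U$ by $U+\RR a_\beta$. This lowers $s$ by one.

Otherwise, the $2s$ images indexed by $P'\cup Q'$ are distinct and
nonzero. We claim that they contain a linearly dependent subfamily $Y$
with at most $4L$ members. If $s\le2L$, take all of them. If $s>2L$,
put $t=2L$. Then
\[
 \binom{2s+t}{t}\Big/\binom{s+t}{t}
 =\prod_{i=1}^t\frac{2s+i}{s+i}\ge\Bigl(\frac32\Bigr)^{2L}>e .
\]
By Lemma~\ref{lem:volume}(2), two different multisets of at most $t$
images have the same sum, which proves the claim. Replace $U$ by the
inverse image of $\RR Y$, and shrink $P'$ and $Q'$ to bases of the new
quotient. This lowers $s$ by at most $4L$. Since $\vol(Y)\ge2$ by
Lemma~\ref{lem:volume}(3), it divides $\vol(X/U)$ by at least two.

The positive integer $\vol(X/U)$ is at most $e$ and never increases.
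Hence the second step occurs fewer than $L$ times, and the bounds on
$|J|$ follow.

Finally, choose an ordered basis of the initial space $U$ among the
members of $X$, and extend it by members of $X$ at each step. When a
pair $(\alpha,\beta)$ is recorded, append $a_\beta$. The difference
$a_\alpha-a_\beta$ then lies in the span of the preceding basis
vectors. If $m$ of the differences are linearly independent,
Lemma~\ref{lem:triangular} gives $2^{m/2}\le e\le2^{L-1}$.
\end{proof}

\subsection{Solutions of minimal support}

\begin{proof}[Proof of Theorem~\ref{thm:support}]
Let $X=(a_i)_{i\in E}$ and $k=\nul(X)$. We must show that
$k\le58L^2$. The subset sums of $X$ are pairwise distinct. Otherwise,
there is an $h\in\ker A$ supported in $E$, with entries in
$\{-1,0,1\}$ and with some entry equal to $-1$. For the largest integer
$t$ with $u+th\ge0$, the solution $u+th$ has smaller support.

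Let $P\subseteq E$ index a basis of $\RR X$. Let $Q$ index a maximal
independent subfamily of the $k$ remaining vectors, and put $r=|Q|$.
The family indexed by $P\cup Q$ has nullity $r$. Suppose that
$r\ge14L^2$. Proposition~\ref{prop:pairs} then supplies $10L^2$
disjoint pairs whose differences span a space $W$ of dimension less
than $2L$. These differences also have distinct subset sums.

With respect to $\ZZ X$, every maximal minor of $X$ is an integer of
absolute value at most $e$. Take coordinates in the basis indexed by
$P$, multiplied by the determinant of that basis. By Cramer's rule,
each difference has integer coordinates in $[-2e,2e]$. A given
coordinate thus takes at most $20eL^2+1$ values on the subset sums, and
fewer than $2L$ coordinates determine a vector of $W$. As
$20eL^2+1\le10L^22^L+1<2^{5L}$, there are fewer than $2^{10L^2}$ subset
sums. This contradiction shows that $r<14L^2$.

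Now apply Lemma~\ref{lem:volume}(2) to the $k$ vectors indexed by
$E\setminus P$, which have rank $r$. It gives
\[
 2^k\le e\binom{r+k}{k}\le2^L\,4^r\Bigl(\frac43\Bigr)^k,
\]
where the second inequality uses the expansion of
$(\frac14+\frac34)^{r+k}$. Since $3/2>\sqrt2$, we conclude that
$k\le2(L+2r)\le58L^2$.
\end{proof}

\section{Triangulations, lattice points, and exchanges}
\label{sec:exchange}

Let $A=(a_1,\ldots,a_n)$ be homogeneous with $\vol(A)\le e$. Choose
coordinates in which $\ZZ A=\ZZ^d$, and let $C$ be the cone generated
by the columns. Write $A_F$ for the columns indexed by $F\subseteq[n]$.
Fix a partition $[n]=P\sqcup Q$ and a real vector $z\in\RR_{>0}^n$ with
\begin{equation}\label{eq:relation}
 \sum_{i\in P}z_ia_i=\sum_{i\in Q}z_ia_i .
\end{equation}
Put $z(F)=\sum_{i\in F}z_i$. Homogeneity gives $z(P)=z(Q)$.

An \emph{exchange} is a pair of distinct vectors $p,q\in\NN^n$ such
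that
\begin{equation}\label{eq:exchange}
 Ap=Aq,\qquad \supp p\subseteq P,\qquad p\le\lceil z\rceil,\qquad
 |p|\le2Le .
\end{equation}
Here the ceiling and the inequality are coordinatewise. Our goal is to
obtain an exchange from the real relation~\eqref{eq:relation}.

\subsection{Reduced costs and mixed volumes}

For $F\subseteq[n]$, define
\[
 \kappa(F)=\dim\bigl(\RR A_F\cap\RR A_{[n]\setminus F}\bigr),\qquad
 \gamma(F)=z(F\cap P)-z(F\cap Q).
\]
Let $c\in\{0,1\}^n$ be the indicator vector of $F$. Choose a
triangulation refining the regular subdivision of $A$ induced by $c$;
see~\cite[Chapter~2]{DRS}. Let $\cT$ be the set of its maximal cells.
Each $\sigma\in\cT$ indexes a basis, and the cones $C_\sigma$ generated
by these bases triangulate $C$. The linear form $\eta_\sigma$ defined
by $\eta_\sigma(a_i)=c_i$ for $i\in\sigma$ satisfies
\[
 r_\sigma(i):=c_i-\eta_\sigma(a_i)\ge0\qquad(1\le i\le n).
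\]
Put $v_\sigma=|\det A_\sigma|$, so that $\sum_\sigma v_\sigma\le e$.
Applying $\eta_\sigma$ to~\eqref{eq:relation} gives
\begin{equation}\label{eq:R}
 R_\sigma:=\sum_{i\in P}z_ir_\sigma(i)
 =\gamma(F)+\sum_{i\in Q}z_ir_\sigma(i).
\end{equation}

\begin{lemma}[Total reduced cost]\label{lem:cost}
For every $i\in[n]$,
\[
 \sum_{\sigma\in\cT}v_\sigma r_\sigma(i)\le\kappa(F)\,e .
\]
\end{lemma}

\begin{proof}
If $F=\varnothing$ or $F=[n]$, all $r_\sigma(i)$ vanish. Assume
otherwise, and let $\widehat K$ be the convex hull of the lifted points
$\widehat a_j=(a_j,c_j)$. It lies in an affine space of dimension $d$.
The simplex with vertices $\widehat a_j$, $j\in\sigma$, and
$\widehat a_i$ has normalized $d$-dimensional volume
$v_\sigma r_\sigma(i)$. These simplices have a common apex in
$\widehat K$, and their bases are nonoverlapping parts of the boundary
of $\widehat K$. The sum is therefore at most the normalized
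$d$-dimensional volume of $\widehat K$.

Put $K_1=\conv A_F$ and $K_0=\conv A_{[n]\setminus F}$. The section of
$\widehat K$ at height $t$ is $tK_1+(1-t)K_0$. Let $V_j$ be the mixed
volume of $j$ copies of $K_1$ and $d-1-j$ copies of $K_0$; see
\cite[Section~5.1]{Sch}. The normalized volume of $\widehat K$ equals
\[
 d!\int_0^1\sum_{j=0}^{d-1}\binom{d-1}{j}V_j\,t^j(1-t)^{d-1-j}\,dt
 =\sum_{j=0}^{d-1}(d-1)!\,V_j .
\]
Since $K_0,K_1\subseteq\conv A$, monotonicity of mixed volumes bounds
each term on the right by $e$. Moreover, $V_j=0$ unless
$d-1-\dim K_0\le j\le\dim K_1$. The number of these indices is
$\dim K_0+\dim K_1+2-d=\kappa(F)$.
\end{proof}

\subsection{States and cycles}

Call $\theta\in\RR^d$ \emph{generic} if $\theta+\ZZ^d$ meets no
hyperplane spanned by columns of $A$. Almost every $\theta$ is generic.
Fix such a vector. A \emph{state of type $\sigma\in\cT$} is a point
\[
 x=\sum_{i\in\sigma}\lambda_i(x)a_i\in\theta+\ZZ^d,
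 \qquad 0<\lambda_i(x)<1 .
\]
There are exactly $v_\sigma$ states of type $\sigma$, and they lie in
the interior of $C_\sigma$. Thus the type of a state is unique, and
there are between $1$ and $e$ states in total.

For $y\in C$, put $\varphi(y)=\min\{c\cdot w:w\ge0,\ Aw=y\}$. Then
$\varphi\ge\eta_\sigma$ on $C$, with equality on $C_\sigma$. Every
$y\in C\cap(\theta+\ZZ^d)$ lies in some $C_\sigma$. Taking the integer
parts of its coordinates in the basis $A_\sigma$, we obtain a state
$x'$ and a vector $q\in\NN^n$ with
\begin{equation}\label{eq:reduction}
 y=x'+Aq,\qquad \varphi(y)=\varphi(x')+c\cdot q .
\end{equation}

\begin{lemma}[Cycles of states]\label{lem:cycle}
Suppose that every state $x$ is assigned a vector $p^x\in\NN^n$
supported in $P$, with $|p^x|\le2L$ and
$\sum_xp^x\le\lceil z\rceil$. Suppose also that each state $x$, of
type $\sigma$ say, satisfies one of the following conditions:
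\begin{enumerate}
\item[(a)] $p^x$ is the $i$th unit vector, and $r_\sigma(i)>0$;
\item[(b)] $x+Ap^x-a_k\in C$ for some $k\in Q$.
\end{enumerate}
Then an exchange exists.
\end{lemma}

\begin{proof}
For each state $x$, we define a state $x'$ and a vector
$q^x\in\NN^n$ with
\begin{equation}\label{eq:successor}
 x+Ap^x=x'+Aq^x .
\end{equation}
In case (b), apply~\eqref{eq:reduction} to $x+Ap^x-a_k$, and increase
the $k$th coordinate of the resulting vector by one. Then
$\supp q^x$ meets $Q$.

Otherwise (a) holds, and we apply~\eqref{eq:reduction} to $x+a_i$. Let
$x+a_i\in C_\tau$. We have $\eta_\tau(x)\le\varphi(x)$ and
$\eta_\tau(a_i)\le c_i$. If the first inequality is an equality, then
$\eta_\sigma-\eta_\tau$ is nonnegative on $C_\sigma$ and vanishes at an
interior point. Hence $\eta_\tau=\eta_\sigma$, and the second
inequality is strict. In either event,
\begin{equation}\label{eq:descent}
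 \varphi(x')+c\cdot q^x=\eta_\tau(x+a_i)<\varphi(x)+c\cdot p^x .
\end{equation}

The map $x\mapsto x'$ has a cycle, of length at most $e$. Let $p$ and
$q$ be the sums of the $p^x$ and $q^x$ over its states. By
\eqref{eq:successor} and the hypotheses, they
satisfy~\eqref{eq:exchange}. If some state of the cycle falls under
(b), then $\supp q$ meets $Q$. If none does, summing~\eqref{eq:descent}
gives $c\cdot q<c\cdot p$. In both cases $p\ne q$.
\end{proof}

\begin{lemma}[Assignment of columns]\label{lem:assignment}
To each state whose type $\sigma$ satisfies $R_\sigma>\kappa(F)e$, one
can assign an index $i\in P$ with $r_\sigma(i)>0$, so that every $i$ is
used at most $\lceil z_i\rceil$ times.
\end{lemma}

\begin{proof}
Let each such state send the weight $z_ir_\sigma(i)/R_\sigma$ to each
$i\in P$. It sends total weight one. By Lemma~\ref{lem:cost}, the index
$i$ receives total weight at most $z_i$. Consequently, the number of
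states in any set is at most the sum of $\lceil z_i\rceil$ over the
indices admissible for some state of the set. Apply Hall's theorem,
with $\lceil z_i\rceil$ copies of each $i$.
\end{proof}

\begin{proposition}\label{prop:cut}
If no exchange exists, then $\gamma(F)\le\kappa(F)e$ for every
$F\subseteq[n]$.
\end{proposition}

\begin{proof}
If $\gamma(F)>\kappa(F)e$, then~\eqref{eq:R} shows that
Lemma~\ref{lem:assignment} applies to all states. Lemma~\ref{lem:cycle}
gives an exchange.
\end{proof}

\section{Random sampling and dimension-independent exchanges}
\label{sec:sampling}

We retain the setting of Section~\ref{sec:exchange}. The choice $F=P$
in Proposition~\ref{prop:cut} involves $\kappa(P)$, which can be of
order $e$. The following result replaces it by a multiple of $L^2$.

\begin{proposition}\label{prop:exchange}
Suppose that $A_P$ and $A_Q$ each have linearly independent columns.
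If $z(P)\ge2^{16}L^2e$, then an exchange exists.
\end{proposition}

For the rest of this section, assume that the hypotheses hold and that
no exchange exists. Put
\[
 \ell=2^{11}L^2 .
\]

\subsection{The weight of the pairs}

The columns of $A$ are distinct, since two equal columns would lie in
different parts and give an exchange with $|p|=1$. Take pairs
$(\alpha_j,\beta_j)$, $j\in J$, as in Proposition~\ref{prop:pairs}. Let
$W$ be the span of their differences $\delta_j$, and let $m=\dim W$.
By that proposition and Lemma~\ref{lem:volume}(3),
\begin{equation}\label{eq:sizes}
 m+1\le2L,\qquad |J|+1\le e .
\end{equation}
Define
\[
 y_j=\min\{z_{\alpha_j},z_{\beta_j}\},\qquad Y=\sum_{j\in J}y_j .
\]

\begin{lemma}\label{lem:weights}
We have $y_j\le e$ for all $j\in J$, and $Y\ge16\ell e$. Moreover, if
$\sigma\subseteq[n]$ indexes a basis, then at most $6L^2$ of the pairs
are disjoint from $\sigma$.
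\end{lemma}

\begin{proof}
Proposition~\ref{prop:cut} with $F=\{\alpha_j\}$ gives
$y_j\le z_{\alpha_j}\le e$.

Let $M\subseteq\ker_\RR A$ consist of the kernel vectors $h$ that
vanish on unpaired indices and satisfy $h_{\alpha_j}+h_{\beta_j}=0$ for
all $j$. It is isomorphic to the space of relations among the
$\delta_j$, so $\dim M=|J|-m$. Therefore
\begin{equation}\label{eq:corank}
 \dim(\ker_\RR A/M)\le4L^2+m\le6L^2 .
\end{equation}

Let $F$ consist of the unpaired indices of $P$ and of both indices of
each pair with $z_{\alpha_j}>z_{\beta_j}$. Then $\gamma(F)=z(P)-Y$. The
map $h\mapsto\sum_{i\in F}h_ia_i$ sends $\ker_\RR A$ onto
$\RR A_F\cap\RR A_{[n]\setminus F}$. Since $F$ separates no pair, it
sends $M$ into $W$. Thus $\kappa(F)\le6L^2+m\le8L^2$, and
Proposition~\ref{prop:cut} gives
\[
 Y\ge z(P)-8L^2e\ge2^{15}L^2e=16\ell e .
\]

Finally, let $J_0$ index the pairs disjoint from a basis $\sigma$. A
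kernel vector can be prescribed arbitrarily outside $\sigma$. Hence
$h\mapsto(h_{\alpha_j}+h_{\beta_j})_{j\in J_0}$ maps $\ker_\RR A$ onto
$\RR^{J_0}$. This map vanishes on $M$, so $|J_0|\le6L^2$
by~\eqref{eq:corank}.
\end{proof}

\subsection{A representative sample}

Let $\xi$ be a sum of independent $\{0,1\}$-valued random variables
with $\mathbb E\xi\le\ell$. Bernstein's inequality
\cite[Chapter~2]{BLM} bounds $\Pr(|\xi-\mathbb E\xi|\ge t)$ by
$2\exp(-t^2/(2\ell+2t/3))$. In particular,
\begin{equation}\label{eq:bernstein}
 \Pr\Bigl(|\xi-\mathbb E\xi|\ge\frac\ell{16}\Bigr)
 \le2\exp\Bigl(-\frac{\ell}{768}\Bigr)
 =2\exp\Bigl(-\frac{8L^2}{3}\Bigr)<2^{-2L^2}.
\end{equation}

For $H\subseteq J$, put $\mu(H)=Y^{-1}\sum_{j\in H}y_j$. A
\emph{halfspace set} is a set $\{j\in J:f(\delta_j)\ge t\}$, where $f$
is a linear form on $W$ and $t\in\RR$. Since $J$ is finite, strict
inequalities define the same collection of sets.

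\begin{lemma}[Approximation of halfspace sets]\label{lem:sample}
There is a set $S\subseteq J$ such that every halfspace set $H$
satisfies
\begin{equation}\label{eq:sample}
 \bigl|\,|S\cap H|-\ell\mu(H)\bigr|\le\frac{\ell}{16}.
\end{equation}
\end{lemma}

\begin{proof}
By Radon's theorem, halfspace sets shatter no $m+2$ indices. The
Sauer--Shelah lemma~\cite[Section~10.2]{Mat} and~\eqref{eq:sizes} bound
their number by
\[
 \sum_{i=0}^{m+1}\binom{|J|}{i}\le(|J|+1)^{m+1}\le2^{2L^2}.
\]
Include each $j$ in $S$ independently with probability $\ell y_j/Y$,
which is at most one by Lemma~\ref{lem:weights}. The mean of
$|S\cap H|$ is $\ell\mu(H)$. The assertion follows
from~\eqref{eq:bernstein} and the union bound.
\end{proof}

Fix such a set $S$. Taking $H=J$ shows that
$15\ell/16\le|S|\le17\ell/16$. From now on, use the constructions of
Section~\ref{sec:exchange} with
\[
 F=[n]\setminus\{\beta_j:j\in S\}.
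\]
For this choice,
\begin{equation}\label{eq:F}
 \kappa(F)\le|S|<2\ell,\qquad \gamma(F)=\sum_{j\in S}z_{\beta_j},
\end{equation}
and, for every $\sigma\in\cT$,
\begin{equation}\label{eq:difference}
 r_\sigma(\beta_j)-r_\sigma(\alpha_j)=
 \begin{cases}
  \eta_\sigma(\delta_j)-1,& j\in S,\\
  \eta_\sigma(\delta_j),& j\in J\setminus S.
 \end{cases}
\end{equation}
Put $H_\sigma=\{j\in J:\eta_\sigma(\delta_j)\ge1\}$. Call $\sigma$
\emph{steep} if $\mu(H_\sigma)\ge1/8$, and \emph{flat} otherwise.

\begin{lemma}[Steep cells]\label{lem:steep}
If $\sigma$ is steep, then $R_\sigma>\kappa(F)e$.
\end{lemma}

\begin{proof}
By~\eqref{eq:difference}, we have $r_\sigma(\beta_j)\ge1$ for
$j\in H_\sigma\setminus S$. Equations~\eqref{eq:R} and~\eqref{eq:F},
together with Lemma~\ref{lem:weights}, give
\[
 R_\sigma\ge\sum_{j\in S\cup H_\sigma}z_{\beta_j}
 \ge\frac Y8\ge2\ell e>\kappa(F)e .\qedhere
\]
\end{proof}

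\begin{lemma}[Flat cells]\label{lem:flat}
There is a generic $\theta$ such that, for every state $x$ of flat type
$\sigma$, the set
\[
 E(x)=\{j\in S:\beta_j\in\sigma,\ \lambda_{\beta_j}(x)\ge1/4\}
\]
has at least $\ell/4$ elements.
\end{lemma}

\begin{proof}
Let $\sigma$ be flat. Then $|S\cap H_\sigma|\le3\ell/16$
by~\eqref{eq:sample}, and hence $|S\setminus H_\sigma|\ge3\ell/4$. For
$j\in S\setminus H_\sigma$, equation~\eqref{eq:difference} gives
$r_\sigma(\alpha_j)>0$, so $\alpha_j\notin\sigma$. By
Lemma~\ref{lem:weights}, all but $6L^2$ of these $j$ have
$\beta_j\in\sigma$. Fix $\ell/2$ such indices.

If $\lambda$ is uniform on $(0,1)^\sigma$, the number of the fixed
indices $j$ with $\lambda_{\beta_j}\ge1/4$ has mean $3\ell/8$.
By~\eqref{eq:bernstein}, the set $B_\sigma$ of vectors $\lambda$ for
which this number is below $\ell/4$ has measure less than $2^{-2L^2}$.

Now choose $\theta$ uniformly in $[0,1)^d$. The expected number of
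points of $\theta+\ZZ^d$ in a measurable set is the measure of that
set. The expected number of states in the union of the sets
$A_\sigma B_\sigma$ is therefore at most
$2^{-2L^2}\sum_\sigma v_\sigma<1$. With positive probability, there is
no such state and $\theta$ is generic.
\end{proof}

\subsection{Construction of the exchange}

Fix $\theta$ as in Lemma~\ref{lem:flat}. The next lemma shows that
condition (b) of Lemma~\ref{lem:cycle} can be met at a state of flat
type, even if a small proportion of the pairs is unavailable.

\begin{lemma}\label{lem:step}
Let $x$ be a state of flat type, and let $J^*\subseteq J$ satisfy
$\mu(J\setminus J^*)\le1/16$. There are a set $D\subseteq J^*$ with
$|D|\le2L$ and an index $k\in Q$ such that
\[
 x+\sum_{j\in D}a_{\alpha_j}-a_k\in C .
\]
\end{lemma}

\begin{proof}
Put $E=E(x)$, and note that $4(m+1)\le8L\le\ell/8$. Consider the
nonempty polytopes
\begin{align*}
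 K&=\Bigl\{\sum_{j\in E}s_j\delta_j:
       0\le s_j\le\frac14,\ \sum_{j\in E}s_j=m+1\Bigr\},\\
 K^*&=(m+1)\conv\{\delta_j:j\in J^*\}.
\end{align*}
We claim that they meet. Otherwise, there is a linear form $f$ with
$f>(m+1)b$ on $K$, where $b=\max_{j\in J^*}f(\delta_j)$. The halfspace
set $H=\{j:f(\delta_j)>b\}$ is disjoint from $J^*$, so
$|S\cap H|\le\ell/8$ by~\eqref{eq:sample}. Hence
$|E\setminus H|\ge\ell/8\ge4(m+1)$. Giving the coefficient $1/4$ to
$4(m+1)$ indices in $E\setminus H$ produces a point of $K$ with
$f\le(m+1)b$. This contradiction proves the claim.

Apply Carath\'eodory's theorem in $W$ to a common point. We obtain
\begin{equation}\label{eq:balance}
 \sum_{j\in E}s_j\delta_j=\sum_{j\in D}t_j\delta_j,
\end{equation}
where $D\subseteq J^*$, $|D|\le m+1\le2L$, and the $t_j\ge0$ have sum
$m+1$. The largest $t_j$ is at least one. After dividing by it, we have
$0\le s_j\le1/4$ and $0\le t_j\le1$, with $t_{j_0}=1$ for some
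$j_0\in D$. By~\eqref{eq:balance},
\[
 x+\sum_{j\in D}a_{\alpha_j}
 =\Bigl(x+\sum_{j\in E}s_j(a_{\alpha_j}-a_{\beta_j})\Bigr)
  +\sum_{j\in D}\bigl((1-t_j)a_{\alpha_j}+t_ja_{\beta_j}\bigr).
\]
The first term on the right belongs to $C$, because
$s_j\le\lambda_{\beta_j}(x)$ for $j\in E$. The last sum is a
nonnegative combination of columns in which $a_{\beta_{j_0}}$ has
coefficient one. Take $k=\beta_{j_0}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exchange}]
We construct vectors $p^x$ as in Lemma~\ref{lem:cycle}. By
Lemmas~\ref{lem:steep} and~\ref{lem:assignment}, the states of steep
type can be assigned unit vectors satisfying condition (a), with sum at
most $\lceil z\rceil$.

Treat the states of flat type one at a time. When $x$ is reached, let
$J^*$ be the set of $j$ for which $\alpha_j$ has so far been used fewer
than $\lceil z_{\alpha_j}\rceil$ times. Each earlier state used at most
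$2L$ columns, so
\[
 \sum_{j\in J\setminus J^*}y_j
 \le\sum_{j\in J\setminus J^*}\lceil z_{\alpha_j}\rceil
 \le2Le\le\frac{Y}{16}.
\]
Take $D$ from Lemma~\ref{lem:step}, and let $p^x$ be the indicator
vector of $\{\alpha_j:j\in D\}$. It satisfies condition (b), and the
sum of the assigned vectors remains at most $\lceil z\rceil$.

Lemma~\ref{lem:cycle} now yields an exchange, contrary to the
assumption made at the beginning of this section.
\end{proof}

\section{The uniform degree bound}\label{sec:uniform}

We pass from exchanges to generators by the usual connectivity
criterion for fibers. Theorem~\ref{thm:support} makes it possible to
reach the independence hypothesis of Proposition~\ref{prop:exchange}
at the cost of a factor $64L^2$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $b\in\NN A$, let $G_b$ be the graph on $\{u\in\NN^n:Au=b\}$ in
which two vectors are adjacent when their supports meet. All its
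vertices have the same coordinate sum $N$. If $u$ and $v$ are adjacent,
then $x^u-x^v$ is a variable times an element of $I_A$. The component
of $I_A$ in multidegree $b$ is spanned by the differences $x^u-x^v$ of
vertices of $G_b$. Thus, when $G_b$ is connected, this component lies
in $(x_1,\ldots,x_n)I_A$. It suffices to prove that $G_b$ is connected
for $N\ge2^{22}L^4e$.

Suppose that it is not. Choose a vertex $u$ of inclusion-minimal
support and a vertex $v$ in another connected component. Their supports
are disjoint. By Theorem~\ref{thm:support}, the polytope
\[
 \{w\in\RR_{\ge0}^n:Aw=b,\ \supp w\subseteq\supp u\}
\]
has dimension $k\le58L^2$. Its point $u$ is a convex combination of at
most $k+1$ vertices, one of which has coefficient at least $1/(k+1)$.
This vertex $w$ satisfies $w\le(k+1)u$. Let $w'$ be any vertex of the
corresponding polytope for $\supp v$, and put
\[
 P=\supp w,\qquad Q=\supp w',\qquad z=\frac{w+w'}{k+1}.
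\]
The sets $P$ and $Q$ are disjoint. Each indexes linearly independent
columns, since $w$ and $w'$ are vertices. The vector $z$ is positive on
$P\cup Q$ and satisfies~\eqref{eq:relation}, and
\[
 z(P)=\frac{N}{k+1}\ge\frac{2^{22}L^4e}{64L^2}=2^{16}L^2e .
\]

The submatrix $A_{P\cup Q}$ has volume at most $e$ by
Lemma~\ref{lem:volume}(1). Proposition~\ref{prop:exchange} gives an
exchange $(p,q)$ for it, which we extend by zero to $\NN^n$. On $P$ we
have $z\le u$. As $u$ is integral, it follows that $p\le u$. Therefore
\[
 u'=u-p+q
\]
is a vertex of $G_b$. Its support meets that of $u$, because
$|p|\le2Le<N$. The columns of $A_P$ are independent, while $Ap=Aq$ and
$p\ne q$. Hence $\supp q$ meets $Q$, and the support of $u'$ also meets
that of $v$. Thus $u$ and $v$ lie in the same component of $G_b$. This
contradiction proves~\eqref{eq:main}.
\end{proof}

\end{document}
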